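\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{lem}{Lemma}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\Ha}{\mathcal H^2}
\newcommand{\T}{\mathcal T}
\newcommand{\Q}{\mathcal Q}
\newcommand{\OO}{\mathcal O}
\newcommand{\BB}{\mathcal B}
\newcommand{\CC}{\mathcal C}
\newcommand{\eps}{\varepsilon}
\newcommand{\Om}{\Omega}
\newcommand{\p}{\partial}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\sgn}{\operatorname{sign}}

\begin{document}

\title{\Large\bf Multiplicity One in the Mean Curvature Flow\\
with Free or Capillary Boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In this paper we consider embedded surfaces which move by mean
curvature in a domain of $\R^3$ and meet its boundary at a fixed
angle. We prove that tangent flows at the first singular time have
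multiplicity one. This holds in every smooth domain for the right
angle, and in every mean convex domain for all angles. No sign is
assumed on the mean curvature of the surfaces. As a consequence we
classify the tangent flows of free boundary discs in a mean convex
domain.
\end{abstract}

\section{Introduction}

In this paper we deal with the first singularities of surfaces moving
by mean curvature inside a container. Let $\Om\subset\R^3$ be a
bounded smooth domain. We call $S=\p\Om$ the \emph{wall} and denote its
outer normal by $N$. Let $\{M_t\}_{0\le t<T}$, $T<\infty$, be a smooth
family of compact embedded surfaces in $\overline\Om$ with
$\p M_t=M_t\cap S$. We assume that $M_t$ bounds an open set $E_t$
relative to $\Om$, with outer normal $\nu$. The family is a \emph{flow
with contact angle} $\theta\in(0,\pi)$ if
\begin{equation}
(\p_tx)^\perp=\vec H\ \ \text{on }M_t,\qquad
\nu\cdot N=-\cos\theta\ \ \text{on }\p M_t .
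\end{equation}
For $\theta=\pi/2$ this is the \emph{free boundary flow}
\cite{St,Bu,Ed,EHIZ,BH}, and for other angles the \emph{capillary flow}.

For closed embedded surfaces, Ilmanen \cite{Il} proved that a tangent
flow at the first singular time is a smooth self-shrinker with an
integer multiplicity. His conjecture that the multiplicity is one was
proved by Bamler and Kleiner \cite{BK}. At a point of the wall there
are two further ways to collapse. Several sheets may meet the wall
along the same curve, or a sheet may lie down on the wall, attached to
it by small necks. Our purpose is to prove the multiplicity one
conjecture in this setting.

When $x_0\in S$ we write $\Pi$ for the tangent plane of $S$ at $x_0$,
translated to the origin. We begin with the free boundary flow (the
terminology is given in \S3).

\begin{thm}
Let $\theta=\pi/2$ and $x_0\in\overline\Om$. Then every nonzero tangent
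flow at $(x_0,T)$ is $\{\sqrt{-t}\,\Sigma\}$ with multiplicity one,
where $\Sigma$ is a smooth, properly embedded shrinker. If $x_0\in S$,
then either $\Sigma=\Pi$, or $\Sigma$ lies in a half-space bounded by
$\Pi$ and meets $\Pi$ orthogonally along its boundary.
\end{thm}

The case $\Sigma=\Pi$ occurs when a shrinking sphere hits a round
obstacle placed off its center. We next show that it cannot occur if
$\Om$ is mean convex, that is, if the mean curvature $H_S$ of the wall
is nonnegative.

\begin{thm}
Let $\Om$ be mean convex, $\theta\in(0,\pi)$ and $x_0\in S$. Then no
tangent flow at $(x_0,T)$ has mass on $\Pi$.
\end{thm}

With Theorem 1.2 we can treat all contact angles.

\begin{thm}
Let $\Om$ be mean convex, $\theta\in(0,\pi)$ and $x_0\in\overline\Om$.
Then every nonzero tangent flow at $(x_0,T)$ is $\{\sqrt{-t}\,\Sigma\}$
with multiplicity one. Here $\Sigma$ is a smooth shrinker, properly
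embedded in $\R^3$ if $x_0\in\Om$, and in an open half-space bounded by
$\Pi$ if $x_0\in S$.
\end{thm}

From Theorems 1.1 and 1.2 we obtain the following. Corollary 1.2 is the
free boundary version of a theorem of Li and Wang \cite{LW1}.

\begin{cor}
Let $\Om$ be mean convex, $\theta=\pi/2$, and let $M_0$ be a disc. Then
every nonzero tangent flow at time $T$ is a plane, a round sphere, a
round cylinder, or half of one of these, with multiplicity one.
\end{cor}

\begin{cor}
Let $\Om$ be mean convex and $\theta=\pi/2$. If the mean curvature is
bounded on $[0,T)$, so is the second fundamental form.
\end{cor}

Let us recall the earlier results. For closed mean convex
hypersurfaces, multiplicity one is due to White \cite{W1,W2}. Other
proofs were given by Sheng and Wang \cite{SW} and by Andrews \cite{An}.
Before \cite{BK}, Li and Wang \cite{LW2} had treated closed surfaces
with type I mean curvature. Recently Sun, Wang and Xue \cite{SWX} gave
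another proof of the theorem of \cite{BK} at the first singular time,
and Han and Wang \cite{HW} treated closed hypersurfaces with bounded
total curvature. With free boundary, multiplicity one was proved for
mean convex hypersurfaces by Edelen, Haslhofer, Ivaki and Zhu
\cite{EHIZ}; for curves see Bao and Sarnataro \cite{BS}. To our
knowledge the problem for general surfaces was open for every $\theta$.
Our proof does not use \cite{BK} and covers closed surfaces too. Unlike
\cite{BK}, we do not continue the flow through singularities. For
$\theta\ne\pi/2$ we make no claim about the regularity of $\Sigma$ up
to $\Pi$.

The scheme of the proof comes from \S6 of Sheng and Wang \cite{SW},
which in turn draws on \cite{W1}. They attach to the flow a thickness
$w(r)$ at scale $r$, and show that a collapsing blow-up sequence
consists of two graphs. In the limit the gap between the graphs solves
the heat equation. It therefore cannot shrink in proportion to the
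scale, and $w(r)/r$ stays away from zero. Without mean convexity the
sheets need not be graphs, since they may be joined by small moving
necks. We make two changes.

(a) We recognize a sheet by its normal vector. Necks are then removed
by a logarithmic cut-off in the Gauss image, a device familiar for
minimal surfaces \cite{FC}. We never need to locate the necks.

(b) We measure the thickness by the reciprocal of the capacity between
sheets of opposite orientation. Reilly's formula \cite{Re}, applied on
both sides of $M_t$, shows that this capacity decreases when the
boundary values evolve by the heat equation on $M_t$. This is a
parabolic form of the eigenvalue estimate of Choi and Wang \cite{CW};
see \cite{DX,BT} for shrinkers. For minimal surfaces, that estimate was
used to prove multiplicity one by Choi and Schoen \cite{CS}, and with
free boundary by Fraser and Li \cite{FL}.

Bamler and Kleiner also show that necks have little effect on the
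separation of the sheets. They work with a pointwise separation
function, whereas our estimates are integral.

Sections 2 and 3 contain preliminaries and terminology. In \S4 we prove
a weak sheeting property, and in \S5 a mean value estimate on the
sheets. Collapsing onto the wall is excluded in \S6, and collapsing of
sheets onto each other in \S7. The proofs of the theorems are completed
in \S8.

\section{Preliminaries}

We take $x_0=0$. If $0\in S$ we assume $N(0)=-e_3$, so that
$\Pi=\{x_3=0\}$. Let $d$ be the distance to $S$. Near $S$ we extend $N$
by $N=-Dd$. We write $A=\nabla\nu$, $H=\operatorname{tr}A$, $K=\det A$
and $\vec H=-H\nu$. Likewise $A_S$ is the derivative of $N$ along $S$.
The symbols $\nabla$, $\Delta$, $\dv^\top$ are tangential operators,
$D$ is the gradient in $\R^3$, and $\p_t$ is the derivative along the
normal motion. Thus $\p_t\nu=\nabla H$.

Exchanging the two sides of $M_t$ if necessary, we assume
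$b:=-\cos\theta\in[0,1)$. Let $W_t=\overline E_t\cap S$, and let
$\bar\nu$ be its outer conormal in $S$. The outer conormal of $M_t$ is
$\sqrt{1-b^2}\,N-b\bar\nu$. Hence, for the measure
$V_t=\Ha|_{M_t}+b\Ha|_{W_t}$, the boundary terms cancel in the formulas
\begin{equation}\label{var}
\begin{aligned}
\frac d{dt}\int\zeta\,dV_t&=\int\zeta_t\,dV_t
 +\int_{M_t}(\vec H\cdot D\zeta-H^2\zeta),\\
\int\dv^\top Y\,dV_t&=-\int_{M_t}\vec H\cdot Y
 \qquad\text{if $Y$ is tangent to $S$.}
\end{aligned}
\end{equation}
In particular the total mass of $V_t$ is bounded.

We fix a smooth function $q$ on $\overline\Om$, positive away from $0$,
such that
\begin{equation}\label{q}
q=|x|^2+O(|x|^3),\qquad |Dq|^2\le\tfrac92q,\qquad
Dq\cdot N=0\ \text{ on }S.
\end{equation}
To construct it, let $q_0=|x|^2$ if $0\in\Om$, and
$q_0=|x+dN|^2+d^2$ if $0\in S$. Take $q=\Phi(q_0)$, extended as a
constant. Here $\Phi$ is concave, equals the identity near $0$, and is
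constant beyond a small value. Note that $|D^2q-2I|\le Cq^{1/2}$ and
$\big||Dq|^2-4q\big|\le Cq^{3/2}$ on $\overline\Om$. Put
\[
\tau=T-t,\qquad \psi=\tau^{-1}e^{-q/4\tau},\qquad
\phi=\vec H+(Dq)^\perp/4\tau .
\]
The next lemma is a form of Huisken's monotonicity formula \cite{Hu};
compare \cite{Bu,Ed}.

\begin{lem}\label{mono}
{\rm(i)} There is $\Lambda$ such that $|M_t\cap B_r|\le\Lambda r^2$ for
all $r>0$ and $t<T$.

{\rm(ii)} $\int\psi\,dV_t$ converges as $t\to T$, and
$\int_0^T\!\int_{M_t}|\phi|^2\psi<\infty$.

{\rm(iii)} For $\zeta_0\in C_c^\infty(\R^3)$ and $L>1$, the oscillation
of $\int\zeta_0(x/\sqrt\tau)\psi\,dV_t$ over $r^2/L\le\tau\le Lr^2$
tends to zero as $r\to0$.
\end{lem}

\begin{proof}
Apply \eqref{var} to $\zeta\psi$ and to $Y=\zeta D\psi$. This gives
\[
\frac d{dt}\int\zeta\psi\,dV_t
=\int\Big(\beta\zeta+\zeta_t-\frac{Dq\cdot D\zeta}{4\tau}\Big)\psi\,dV_t
+\int_{M_t}(\phi\cdot D\zeta-\zeta|\phi|^2)\psi ,
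\]
where $\beta=(|Dq|^2-4q)/16\tau^2+(4-\dv^\top Dq)/4\tau$. Considering
$q\le\tau^{3/4}$ and $q>\tau^{3/4}$ separately, we find
$|\beta|\psi\le C\tau^{-7/8}\psi+C$. The choice $\zeta=1$ gives (ii).
The same computation with $t+r^2$ in place of $T$ gives (i). For
$\zeta=\zeta_0(x/\sqrt\tau)$, both $|D\zeta|$ and
$\zeta_t-Dq\cdot D\zeta/4\tau=(2x-Dq)\cdot D\zeta/4\tau$ are
$O(\tau^{-1/2})$. So (iii) follows from (ii) and Cauchy's inequality.
\end{proof}

We also need Ilmanen's local Gauss--Bonnet estimate \cite{Il}, with the
contact line taken into account.

\begin{lem}\label{GB}
For all small $r$ and all $t<T$,
\[
r^{-1}|\p M_t\cap B_r|+\int_{M_t\cap B_r}|A|^2
\le C\Big(1+\int_{M_t\cap B_{4r}}H^2\Big).
\]
\end{lem}

\begin{proof}
Dilate so that $r=1$, and write $M=M_t$. The divergence theorem for a
cut-off of $N$ gives
$\ell:=|\p M\cap B_2|\le C\int_{M\cap B_4}(1+|H|)$.

For generic $\varrho\in(1,2)$, let $n_\varrho$ be the number of points
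of $\p M\cap\p B_\varrho$, and $\kappa_\varrho$ the total curvature of
the space curves $M\cap\p B_\varrho$. The topology of $M$ is fixed. So
$M\cap B_\varrho$ has bounded genus and, by Fenchel's theorem, at most
$C(1+n_\varrho+\kappa_\varrho)$ boundary circles. The geodesic
curvature of $\p M$ in $M$ is $-b$ times that of $\p W_t$ in $S$, up to
an error $O(|A_S|)$. By Gauss--Bonnet in the disc $S\cap B_\varrho$,
the latter has bounded integral over each component of
$\p M\cap B_\varrho$. Hence Gauss--Bonnet on $M\cap B_\varrho$ gives
\[
-\int_{M\cap B_\varrho}K\le C(1+\ell+n_\varrho+\kappa_\varrho).
\]
We have $\int_1^2n_\varrho\,d\varrho\le\ell$, and the curvature of
$M\cap\p B_\varrho$ is at most $(|A|+1)/\big|\nabla|x|\big|$. Let
$\eta(\varrho)$ decrease from $1$ to $0$ on $[1,2]$. Multiplying by
$-(\eta^2)'$ and using the coarea formula, we get
$-\int\eta^2K\le C(1+\ell+\int\eta|A|)$. Since $|A|^2=H^2-2K$, the
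lemma follows by Cauchy's inequality.
\end{proof}

A \emph{shrinker} is a surface with $\vec H+x^\perp/2=0$. Besides
Allard's compactness and regularity theorems \cite{Al}, we use the
following known results.

(I) Let $M_j$ be $C^2$ surfaces without boundary, properly embedded in
an open set $O\subset\R^3$. Suppose that on compact subsets the areas
and $\int|A|^2$ are bounded, and $\int|\vec H+x^\perp/2|^2\to0$. Then a
subsequence converges as varifolds to a smooth shrinker, properly
embedded in $O$, with locally constant integer multiplicity. Moreover
$\int|A|^2$ is lower semicontinuous. This is established in the proof
of Theorems 1 and 2 of \cite{Il}, where the $M_j$ are time slices with
these properties.

(II) A properly embedded shrinker $\Sigma\subset\R^3$ without boundary
is connected \cite{CM2}. With $\gamma=e^{-|x|^2/4}$, it satisfies
$\int_\Sigma|\nabla v|^2\gamma\ge\frac14\int_\Sigma v^2\gamma$ for all
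bounded smooth $v$ with $\int_\Sigma v\gamma=0$ \cite{DX,BT}.

(III) Let $0\in\Om$ or $\theta=\pi/2$, and consider a blow-up sequence
converging to a tangent flow. Every limit of points of the sequence at
a negative time lies in the support of the tangent flow. If the tangent
flow is smooth, of multiplicity one and different from $\Pi$, the
convergence is locally smooth. If in addition it is flat, or if the
tangent flow is zero, then $|A|$ is bounded near $(0,T)$. These are the
standard consequences of the monotonicity formulas and local regularity
theorems of White \cite{W3} and Edelen \cite{Ed}.

\section{Terminology and notation}

For $r_j\to0$, the flows $M^j_t=r_j^{-1}M_{T+r_j^2t}$, $t<0$, form a
\emph{blow-up sequence}. We keep the letters $S$, $N$, $d$ for the
dilated objects. Thus $|A_S|\to0$. A subset of $M^j$ is measured by
$d\Ha\,dt$, and $\iint$ denotes the corresponding integral. We pass to
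subsequences without comment.

\emph{Tangent flow.} A weak limit of the measures $\Ha|_{M^j_t}\,dt$.

\emph{Symmetric case.} The case where $0\in\Om$ or $\theta=\pi/2$.

\emph{Adapted field.} A smooth unit vector field $X$ such that along
$S$ either $X=\pm N$, or $\theta=\pi/2$ and $X\perp N$. We always write
\[
a=\nu\cdot X,\qquad a_0=(1+b)/2,\qquad I=\{s:\ a_0<|s|<1\}.
\]

\emph{Profile.} An even function $\xi:[-1,1]\to[0,1]$ with
$\xi'\in C_c^\infty(I)$, $\xi(0)=0$ and $\xi(1)=1$. Its energy is
$e(\xi)=\int_{-1}^1(1-s^2)\xi'(s)^2ds$. Since $\int^1ds/(1-s^2)$
diverges, there are profiles of arbitrarily small energy.

\emph{Weak sheeting.} Let $\Q=B_R\times[-1,-\delta]$ with $\delta>0$.
Let $X_j$ be adapted fields near $M^j\cap\Q$, bounded in $C^1$ in space
and time. We say that sets $\OO_j\subset M^j\cap\Q$ are weakly sheeted
with respect to $X_j$ if
\begin{equation}\label{ws}
\iint_{\OO_j}(1-|a|)\to0,\qquad
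\inf_\xi\ \limsup_{j\to\infty}\iint_{\OO_j}|\nabla\xi(a)|^2=0,
\end{equation}
where the infimum is over all profiles.

\medskip\noindent{\bf Remark 3.1.}

(i) By Lemmas \ref{mono} and \ref{GB}, on compact subsets of $\{t<0\}$,
\begin{equation}\label{bd}
\iint\Big|\vec H+\frac{x^\perp}{2|t|}\Big|^2\to0,\qquad
\iint|A|^2+\int|\p M^j_t|\,dt\le C.
\end{equation}
So $H^2$ is equi-integrable. If the sets $\BB_j\subset M^j$ lie in a
fixed compact subset of $\{t<0\}$ and their measures tend to zero, then
\begin{equation}\label{small}
\iint_{\BB_j}(1+|H|)(1+|A|)\to0 .
\end{equation}

(ii) By Lemma \ref{mono}(iii), the dilated measures $V^j_t$ converge,
locally uniformly in $t<0$, to a self-similar family. We denote its
member at $t=-1$ by $\mu$. This family agrees with the tangent flow
away from $\Pi$, and everywhere in the symmetric case. For almost every
$t$, the slices $M^j_t/\sqrt{-t}$ satisfy the hypotheses of (I) away
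from $\Pi$. We call such times \emph{good}.

(iii) In the symmetric case a nonzero $\mu$ has the form $m\Ha|_\Sigma$
with $m$ a positive integer. If $0\in\Om$, this follows from (I) and
(II), and we put $\hat\Sigma=\Sigma$.

If $0\in S$, we flatten the wall by Fermi coordinates, which converge
smoothly to the identity, and reflect a good slice in $\Pi$. The result
is an embedded $C^2$ surface. The mean curvature changes only by
$o(1)(1+|A|)$, so (I) and (II) give a connected shrinker $\hat\Sigma$,
symmetric about $\Pi$. By symmetry and analyticity, $\hat\Sigma$ equals
$\Pi$ or meets it orthogonally. We have
$\Sigma=\hat\Sigma\cap\{x_3\ge0\}$, and $m$ is an integer by Allard's
compactness theorem.

(iv) In the situation of (iii), let $X(\cdot,t)$ be the gradient of the
signed distance to $\sqrt{-t}\,\hat\Sigma$. If $0\in\Om$ put $X_j=X$.
If $0\in S$, let $X_j$ be the normalized pull-back of $X$ by the Fermi
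coordinates. The \emph{normal fields} $X_j$ are adapted. By (III) they
are defined near $M^j\cap\Q$ for large $j$. For a smooth $\zeta\ge0$
with compact support near $\hat\Sigma$,
\begin{equation}\label{or}
\limsup_{j\to\infty}\Big|\int_{M^j_{-1}}\zeta a\Big|\le\int_\Sigma\zeta .
\end{equation}
Indeed, the integral on the left equals
$\int_{E^j}\dv(\zeta X_j)-\int_{W^j}\zeta X_j\cdot N$, and the dilated
sets $E^j$ converge to a union of components of the complement of
$\Sigma$. If $\Sigma\ne\Pi$, the second term vanishes and \eqref{or}
follows. If $\Sigma=\Pi$, the expression is, up to sign and $o(1)$, the
integral of $\zeta$ over $W^j$ or over $S\setminus W^j$.

Inequality \eqref{or} says that both orientations occur when $m\ge2$.
It holds, with the same proof, whenever boundaries of sets converge to
a multiple of a smooth surface in an open subset of $\R^3$.

\section{Weak sheeting}

The Gauss map of a minimal surface is conformal. The following lemma is
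an approximate and localized form of this fact.

\begin{lem}\label{gauss}
Let $M$ be a time slice or a two-sided surface without boundary, let
$X$ be adapted, and let $\xi$ be a profile. There are a compact set
$J\subset I$ and a constant $C_\xi$, depending only on $\xi$ and $b$,
such that for every Lipschitz $\eta\ge0$ with compact support,
\begin{align*}
\int\eta|\nabla\xi(a)|^2\le{}&C_0\,e(\xi)\int\eta|A|^2
 +C_\xi\int_{\p M}\eta|A_S|\\
&+C_\xi\int_{\{a\in J\}}
 \Big(\eta\big(H^2+|DX|^2+|DX||A|\big)+|\nabla\eta||A|\Big).
\end{align*}
Here $C_0$ depends only on $b$.
\end{lem}

\begin{proof}
We have $\nabla a=AX^\top+O(|DX|)$, $\nabla X^\top=-aA+O(|DX|)$ and
$|X^\top|^2=1-a^2$. With $\varphi(s)=(1-s^2)\xi'(s)^2$, this gives
\begin{equation}\label{g1}
|\nabla\xi(a)|^2\le2\varphi(a)(H^2-2K)+C\xi'(a)^2|DX|^2 .
\end{equation}
Fix an even $\varphi_0\in C_c^\infty(I)$ with integral $1$. The
function $\varphi-e(\xi)\varphi_0$ has integral zero on each component
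of $I$. Hence it equals $((1-s^2)\Psi)'$ for some
$\Psi\in C_c^\infty(I)$. Let $J$ contain the supports of $\Psi$ and
$\xi'$.

The tensor $P=H\,\mathrm{Id}-A$ is divergence free, and
$PA=K\,\mathrm{Id}$. Therefore
\begin{equation}\label{g2}
\dv^\top\big(\Psi(a)PX^\top\big)
=\big(\varphi-e(\xi)\varphi_0\big)(a)\,K+O(|DX||A|),
\end{equation}
and the error vanishes unless $a\in J$. We examine the flux through
$\p M$. If $X=\pm N$, then $|a|=b<a_0$ there and the flux is zero. If
$\theta=\pi/2$ and $X\perp N$, then $X^\top$ is tangent to $\p M$.
Differentiating $\nu\cdot N=0$ gives $PX^\top\cdot N=A_S(X^\top,\nu)$.

Now multiply \eqref{g2} by $\eta$, integrate by parts, and insert the
result in \eqref{g1}. Since $2|K|\le|A|^2$, the lemma follows.
\end{proof}

\begin{lem}\label{sheet}
{\rm(i)} In the symmetric case, if the tangent flow is nonzero, the
sets $M^j\cap\Q$ are weakly sheeted with respect to the normal fields.

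{\rm(ii)} Let $0\in S$, $\theta\in(0,\pi)$ and $\sigma_j\to0$. Then the
sets $M^j\cap\Q\cap\{d<\sigma_j\}$ are weakly sheeted with respect to
$N$.
\end{lem}

\begin{proof}
Let $\eta_0\in C_c^\infty(B_{R+1})$ be a cut-off function equal to $1$
on $B_R$.

(i) At good times the slices converge as varifolds, so
$\iint(1-|a|)\to0$ locally. In particular the measure of $\{a\in J\}$
tends to zero. Integrate Lemma \ref{gauss} in time with $\eta=\eta_0$.
By \eqref{bd} and \eqref{small},
\[
\limsup_{j\to\infty}\iint\eta_0|\nabla\xi(a)|^2\le Ce(\xi),
\]
with $C$ independent of $\xi$. This gives \eqref{ws}.

(ii) Here $|\nabla d|^2=1-a^2$ and $|\Delta d|\le C+|H|$. Since $d=0$
on $\p M^j_t$,
\[
\int_{\{d<\sigma\}}\eta_0(1-a^2)
=-\int\min(d,\sigma)\,\dv^\top(\eta_0\nabla d)
\le C\sigma\int_{B_{R+1}}(1+|H|).
\]
This proves the first condition in \eqref{ws}. As $R$ is arbitrary, it
also shows that the measure of $\{a\in J,\ d<\sqrt{\sigma_j}\}$ tends
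to zero locally.

Let $h=\eta_0\chi(a)$, where $\chi\in C_c^\infty(I)$ equals $1$ on $J$.
Then $h$ vanishes near $\p M^j_t$, and $|\nabla d|\ge c>0$ on its
support. Integration by parts gives
\[
\int\frac{h^2|\nabla d|^2}{d^2}
=\int\frac{2h\nabla h\cdot\nabla d+h^2\Delta d}{d}
\le C\int_{B_{R+1}}\frac{|h|}d\,(1+|A|).
\]
By Cauchy's inequality and \eqref{bd},
\begin{equation}\label{hardy}
\iint_{\{a\in J\}}\eta_0^2\,d^{-2}\le C_\xi .
\end{equation}

Let $\eta_j(d)$ be $1$ for $d\le\sigma_j$, $0$ for
$d\ge\sqrt{\sigma_j}$, and linear in $\log d$ in between. Apply Lemma
\ref{gauss} with $\eta=\eta_0\eta_j$. By \eqref{hardy}, the term
containing $\nabla\eta_j$ has time integral at most
$C_\xi/|\log\sigma_j|$. The other terms are treated as in (i).
\end{proof}

We do not assume uniqueness of tangent flows. In the symmetric case let
$\T$ be the set of all the measures $\mu$ of Remark 3.1. It is the
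limit set of a continuous precompact curve, so it is compact and
connected. By Lemma \ref{mono} its elements have the same Gaussian
area. So either $\T=\{0\}$ or $0\notin\T$. The next statement is
essentially the compactness theorem of \cite{CM1}.

\begin{cor}\label{cpt}
Suppose $0\notin\T$. Then convergence in $\T$ implies locally smooth
convergence of the surfaces $\hat\Sigma$, and all elements of $\T$ have
the same multiplicity $m$.
\end{cor}

\begin{proof}
Let $m_i\Ha|_{\Sigma_i}\to m\Ha|_\Sigma$ in $\T$. A shrinker has
Gaussian area at least that of a plane, so the $m_i$ are bounded. Hence
$\hat\Sigma_i\to k\hat\Sigma$ for an integer $k\ge1$, as varifolds and
locally in Hausdorff distance. By Lemma \ref{GB} and (I),
$\int_{\hat\Sigma_i}|A|^2$ is locally bounded.

Let $X$ be the normal field of $\hat\Sigma$, and $\eta_0$ a cut-off
function equal to $1$ on a large ball. Put $v_i=\eta_0\,\xi(a)\sgn a$
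on $\hat\Sigma_i$. Choose first the ball and then $\xi$. By Lemma
\ref{gauss}, $\limsup\int|\nabla v_i|^2\gamma$ can be made arbitrarily
small. In the limit the $\gamma$-average of $v_i^2$ is close to $1$,
while by \eqref{or} that of $v_i$ is at most $1/k$ in absolute value.
By (II), $k=1$.

Allard's regularity theorem now gives smooth convergence. It follows
that $\Sigma_i=\Pi$ for large $i$ if and only if $\Sigma=\Pi$, and so
$m_i=m$. As $\T$ is connected, the multiplicity is constant.
\end{proof}

\section{A mean value estimate}

The following lemma takes the place of the Harnack inequality in
\cite{SW}. It shows that in the limit no heat enters a sheet through
the necks.

\begin{lem}\label{mv}
There is $R\ge4$, depending only on $\Lambda$, with the following
property. Let $0<\delta<\frac12$, and let $\OO_j$ be weakly sheeted in
$\Q=B_R\times[-1,-\delta]$. Let $g_j:M^j\cap\Q\to[0,2]$ vanish outside
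$\OO_j\cap\{|a|>a_0\}$. Suppose that on $\{|a|>a_0\}$,

{\rm(a)} $g_j$ is continuous, and for $t>-1$ it is the positive part of
a smooth function;

{\rm(b)} $(\p_t-\Delta)g_j\le0$ where $g_j>0$, and $g_j$ has zero
conormal derivative on $\p M^j_t$.

\noindent If $\int_{M^j_{-1}\cap B_R}g_j^2\le\frac1{32}$, then the
measure of $\{g_j>\frac12\}\cap(B_1\times[-\frac12,-\delta])$ tends to
zero.
\end{lem}

\begin{proof}
\emph{Step 1.} Write $g=g_j$ and $\xi=\xi(a)$. Let $\zeta$ be the
product of a smooth positive function and $\eta^2$, where $\eta$ is a
radial cut-off function supported in $B_R$ and equal to $1$ on
$B_{R-1}$. Assume $\zeta$ is even in $x_3$. Put
$Q(\zeta)=\zeta_t+\dv^\top D\zeta+|D^\perp\zeta|^2/\zeta$. We claim
that
\begin{equation}\label{en}
\frac d{dt}\int g^2\xi^2\zeta+\int\zeta\xi^2|\nabla g|^2
\le\int g^2\xi^2Q(\zeta)+32\int_{\OO_j}\zeta|\nabla\xi|^2+\eps_j(t),
\end{equation}
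where $\int|\eps_j|\,dt\to0$ for fixed $\xi$ and $\zeta$.

Either $\xi$ vanishes near $\p M^j_t$, or $\theta=\pi/2$ and the
boundary moves normally. So
\begin{align*}
\frac d{dt}\int g^2\xi^2\zeta\le{}&
\int\xi^2\zeta\,(\Delta g^2-2|\nabla g|^2)+\int g^2\zeta\,\p_t\xi^2\\
&+\int g^2\xi^2(\zeta_t+\vec H\cdot D\zeta-H^2\zeta).
\end{align*}
Let $\BB_j=\OO_j\cap\{a\in\operatorname{supp}\xi'\}$. Its measure tends
to zero by \eqref{ws}. Integrating by parts twice,
\[
\int\xi^2\zeta\Delta g^2=\int g^2\xi^2\Delta\zeta
+\int g^2\nabla\xi^2\cdot\nabla\zeta
-\int\zeta\nabla\xi^2\cdot\nabla g^2
-\int_{\p M^j_t}g^2\xi^2D\zeta\cdot N .
\]
The second term on the right is at most $C\int_{\BB_j}(1+|A|)$. The
third is at most
$\frac12\int\zeta\xi^2|\nabla g|^2+32\int_{\OO_j}\zeta|\nabla\xi|^2$.
In the last, $D\zeta\cdot N\to0$ uniformly, because $\zeta$ is even.

Next, $\p_ta=\nabla H\cdot X_j+O(1+|H|)$. We integrate the term with
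$\nabla H$ by parts. There is no boundary term, since on $\p M^j_t$
either $\xi=0$ or $X_j$ is orthogonal to the conormal. We obtain
\[
\int g^2\zeta\,\p_t\xi^2\le\frac12\int\zeta\xi^2|\nabla g|^2
+C\int_{\BB_j}(1+|H|)(1+|A|).
\]
Finally $\Delta\zeta=\dv^\top D\zeta+\vec H\cdot D\zeta$ and
$2\vec H\cdot D\zeta-H^2\zeta\le|D^\perp\zeta|^2/\zeta$. Together with
\eqref{bd} and \eqref{small}, this proves \eqref{en}.

\emph{Step 2.} Suppose the conclusion fails, and fix a profile $\xi_0$.
By \eqref{en} with $\zeta=\eta^2$ and by \eqref{bd},
$\iint_{B_2}|\nabla(g\xi_0)|^2$ is bounded. By Chebyshev's inequality
there are times $t_j\to t_*\in[-\frac12,-\delta]$ at which
\[
|\{g\xi_0>\tfrac12\}\cap B_1|\ge c,\qquad
\int_{B_2}\big(|\nabla(g\xi_0)|^2+H^2\big)+|\p M^j_{t_j}\cap B_2|\le C,
\]
and $\int_{\OO_j}(1-|a|)\to0$. By the coarea formula there are regular
values $c_j\in(\frac14,\frac12)$ such that the surfaces
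$\{g\xi_0>c_j\}$ have bounded first variation in $B_2$. They converge
to an integral varifold $G$ with positive mass in $\overline B_1$.

Let $y\in\overline B_1$ be a point where $G$ has an approximate tangent
plane of multiplicity at least one. Put
\[
\rho_y(x,t)=\frac1{4\pi(s-t)}\,e^{-|x-y|^2/4(s-t)} .
\]
We fix $s\in(t_*,0)$ so close to $t_*$ that
$\int_{B_2}\rho_y(\cdot,t_*)\,d\|G\|>\frac12$. Let $\bar y$ be the
reflection of $y$ in $\{x_3=0\}$, and $\zeta=\eta^2(\rho_y+\rho_{\bar y})$.
For every profile $\xi$,
\begin{equation}\label{low}
\liminf_{j\to\infty}\int_{M^j_{t_j}}g^2\xi^2\zeta\ge\frac1{32}.
\end{equation}

On the other hand, $Q$ is subadditive and $Q(\rho_y)=Q(\rho_{\bar y})=0$.
So $Q(\zeta)\le0$ in $B_{R-1}$, and $Q(\zeta)\le Ce^{-R}$ elsewhere
with an absolute constant $C$. We choose $R$ so that
$4C\Lambda R^2e^{-R}<\frac1{100}$. At $t=-1$ we have $\zeta\le1/\pi$.
Integrating \eqref{en} from $-1$ to $t_j$, we see that the left side of
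\eqref{low} is at most
\[
\frac1{32\pi}+\frac1{100}
+C_\zeta\limsup_{j\to\infty}\iint_{\OO_j}|\nabla\xi|^2 .
\]
The function $\zeta$ does not depend on $\xi$. By \eqref{ws} we can
choose $\xi$ so that this is less than $\frac1{32}$, a contradiction.
\end{proof}

From now on $R$ is the constant of Lemma \ref{mv}.

\section{Noncollapsing at the wall}

In this section $\Om$ is mean convex, $0\in S$, and $\theta$ is
arbitrary. The gap between a sheet and the wall is the function $d$.
Near $S$ we have $\operatorname{tr}D^2d\le0$ and $D^2d\,Dd=0$. Hence
\[
(\p_t-\Delta)d=-\operatorname{tr}D^2d+D^2d(\nu,\nu)\ge-C|\nabla d|^2 .
\]
It follows that $(\p_t-\Delta)\sqrt d\ge0$ where $d$ is small and
positive. We define the thickness at scale $r$ by
\[
w(r)=\max\Big\{\sigma\in(0,r]:\
|M_{T-r^2}\cap B_{Rr}\cap\{d<\sigma\}|\le\tfrac1{32}r^2\Big\}>0 .
\]

\begin{lem}\label{w1}
Let $r_j\to0$, $\sigma_j\to0$ and $0<\sigma_jr_j\le w(r_j)$. Then for
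every $\delta\in(0,\frac12)$, the measure of
$M^j\cap\{d<\sigma_j/4\}$ in $B_1\times[-\frac12,-\delta]$ tends to
zero.
\end{lem}

\begin{proof}
By Lemma \ref{sheet}(ii), we can apply Lemma \ref{mv} to
$g_j=(1-\sqrt{d/\sigma_j})_+$ on $\{|a|>a_0\}$. Note that this set does
not meet $\p M^j_t$. The remaining set $\{d<\sigma_j,\ |a|\le a_0\}$
has measure tending to zero by \eqref{ws}.
\end{proof}

\begin{lem}\label{w2}
Let $\lambda=1/(16R)$. There are $c_0>0$ and scales $\varrho_k\to0$
such that $\lambda\le\varrho_{k+1}/\varrho_k\le2\lambda$ and
$w(\varrho_k)\ge c_0\varrho_k$.
\end{lem}

\begin{proof}
We claim that for some $c_0>0$ and every $r\le c_0$, there is
$r'\in[\lambda r,2\lambda r]$ with
\begin{equation}\label{st}
w(r')\ge\tfrac14\min\{w(r),c_0r\}.
\end{equation}
Otherwise the claim fails for $c_0=1/j$ and some $r_j\le1/j$. Put
$\sigma_j=\min\{w(r_j)/r_j,1/j\}$. By Lemma \ref{w1} there are
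$t_j\in[-4\lambda^2,-\lambda^2]$ such that the area of
$M^j_{t_j}\cap B_1\cap\{d<\sigma_j/4\}$ tends to zero. Then
$r'=r_j\sqrt{-t_j}$ satisfies \eqref{st} for large $j$, a
contradiction.

By \eqref{st}, $w(r')/r'\ge2\min\{w(r)/r,c_0\}$. We iterate this and
discard finitely many scales.
\end{proof}

\section{Capacity between sheets}

In this section we assume one of the following.

(N) $\theta=\pi/2$.

(D) $\Om$ is mean convex and $0\in\Om$.

\noindent Both belong to the symmetric case. We use the heat equation
on $M_t$ with zero Neumann data in case (N), and with zero Dirichlet
data in case (D).

Fix a smooth function $h$ on $\overline\Om$ with
$Dh\cdot N\le-\max|A_S|$ on $S$. Put
\[
f=\frac q{5\tau}+h,\qquad\omega=e^{-f}.
\]
For a Lipschitz function $u$ on $M_t$, vanishing on $\p M_t$ in case
(D), define
\[
\CC_t(u)=\min\Big\{\int_\Om|DU|^2\omega\,dx:\ U=u\text{ on }M_t\Big\}.
\]
Here $U\in H^1(\Om)$ in case (N), and $U\in H^1_0(\Om)$ in case (D).

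\begin{lem}\label{cap}
Let $u$ solve $\p_tu=\Delta u$ for $t>t_0$, with the above boundary
condition and Lipschitz initial data. Then
$e^{-Ct}\tau^{-4/5}\CC_t(u)$ is nonincreasing on $[t_0,T)$, where $C$
depends only on $q$ and $h$.
\end{lem}

\begin{proof}
The solution is continuous in $H^1$ at $t_0$ and smooth afterwards, so
it suffices to consider $t>t_0$. The minimizer $U$ satisfies
$\dv(\omega DU)=0$ off $M_t$. On $S$ it satisfies $U_N=0$ in case (N)
and $U=0$ in case (D).

On each side of $M_t$, $U$ is smooth up to the boundary away from the
edge $\p M_t$, and of class $C^1\cap W^{2,2}$ up to the edge. In case
(N) this follows by even reflection in Fermi coordinates and $W^{2,p}$
estimates. In case (D) it is the standard regularity of the Dirichlet
problem at an edge of angle less than $\pi$ \cite{MR}.

Let $\sum$ denote the sum over the two sides of $M_t$. For each side
let $n$ be the outer normal, $A_n=\nabla n$ and
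$H_n=\operatorname{tr}A_n$. Put $\Theta=2DU\otimes DU-|DU|^2I$. For any
vector field $Y$ we have, off $M_t$,
\begin{equation}\label{rel}
\dv(\omega\Theta Y)=2\omega DY(DU,DU)-\dv(\omega Y)|DU|^2 .
\end{equation}

\emph{Step 1.} Choose diffeomorphisms of $\overline\Om$ which carry
$M_t$ to the nearby slices, with velocity $Z$ at time $t$. Then $Z$ is
tangent to $S$, and $Z=-H_nn+Z^\top$ on $M_t$. Let $v$ be a smooth
extension of $\Delta u+Z^\top\cdot\nabla u$, vanishing on $S$ in case
(D). We transport $U$ by the diffeomorphisms and correct its values on
the surface by a smooth function. This comparison shows that $\CC_t(u)$
is locally Lipschitz, and that its upper right derivative is at most
\[
\int_\Om\Big(\omega_t|DU|^2+\dv(\omega Z)|DU|^2-2\omega DZ(DU,DU)
+2\omega DU\cdot Dv\Big).
\]
We integrate by parts on each side, using \eqref{rel}. The wall
contributes nothing. On $M_t$ we have
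$2U_nv-\Theta(Z,n)=2U_n\Delta u+H_n(U_n^2-|\nabla u|^2)$, and the terms
$H_n|\nabla u|^2$ from the two sides cancel. Hence
\begin{equation}\label{c1}
\frac d{dt}\CC_t(u)\le\int_\Om\omega_t|DU|^2
+\sum\int_{M_t}\omega\,(2U_n\Delta u+H_nU_n^2).
\end{equation}

\emph{Step 2.} Let $F=\omega(\Theta Df-D^2U\,DU)$. By \eqref{rel} and
the equation $\operatorname{tr}D^2U=Df\cdot DU$,
\[
\dv F=(\operatorname{tr}D^2\omega)|DU|^2+\omega D^2f(DU,DU)
-\omega|D^2U|^2 .
\]
On a smooth face of the boundary of either side,
\[
D^2U(DU,n)=U_n(Df\cdot DU-\Delta U-H_nU_n)
+\nabla U\cdot\nabla U_n-A_n(\nabla U,\nabla U).
\]
Therefore
\begin{equation}\label{flux}
\begin{aligned}
F\cdot n={}&\omega\big(2U_n\Delta U+H_nU_n^2+A_n(\nabla U,\nabla U)
-f_n|\nabla U|^2\big)\\
&-\dv^\top(\omega U_n\nabla U).
\end{aligned}
\end{equation}

We apply the divergence theorem with a cut-off at distance $\eps$ from
the edge. The error in the interior is bounded by a constant times the
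$L^2$ norm of $D^2U$ near the edge, so it tends to zero with $\eps$.
The last term of \eqref{flux} vanishes on $S$. On $M_t$ it produces the
integral over $\p M_t$ of $\omega\sum U_n$ times the conormal
derivative of $u$. In case (N) the conormal derivative is zero. In case
(D), $DU$ at the edge is determined by the values of $U$ on $M_t$ and
$S$. It is thus the same from both sides, and $\sum U_n=0$.

On $M_t$, the terms with $A_n$ and $f_n$ cancel between the two sides.
On $S$, the bracket in \eqref{flux} is
$A_S(\nabla U,\nabla U)-f_N|\nabla U|^2\ge0$ in case (N), and
$H_SU_N^2\ge0$ in case (D). So the last term of \eqref{c1} is at most
$\int\dv F$. With $e=DU/|DU|$ we obtain
\[
\frac d{dt}\CC_t(u)\le\int_\Om
\big(-f_t+|Df|^2-\operatorname{tr}D^2f+D^2f(e,e)\big)|DU|^2\omega .
\]
By \eqref{q}, the bracket is at most
\[
-\frac q{5\tau^2}+\frac{9q}{50\tau^2}-\frac4{5\tau}
+C\frac{\sqrt q}\tau+C\ \le\ C-\frac4{5\tau}.\qedhere
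\]
\end{proof}

The capacity has the dimension of a length, so the scale invariant rate
of decay is $\tau^{1/2}$. Lemma \ref{cap} gives a faster rate, and this
is what excludes multiple sheets.

\begin{lem}\label{one}
In case {\rm(N)} or {\rm(D)}, every nonzero tangent flow has
multiplicity one.
\end{lem}

\begin{proof}
Suppose not. By Corollary \ref{cpt}, all elements of $\T$ have the same
multiplicity $m\ge2$. Every $\hat\Sigma$ meets $\overline B_2$, since
$\Delta|x|^2=4-|x^\perp|^2$ on a shrinker. By compactness we can fix
$\eps\in(0,a_0/100)$ such that $|\Sigma\cap B_{R-1}|>\eps$ for all
elements of $\T$.

For small $r$ put $M(r)=r^{-1}M_{T-r^2}$. Choose an element of $\T$
closest to $\Ha|_{M(r)}$ in a metric for weak convergence. Let $X^r$ be
the gradient of a signed distance to the corresponding $\hat\Sigma$. By
Corollary \ref{cpt} and (III), $X^r$ is defined on $M(r)\cap B_{R+1}$.
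Along any convergent blow-up sequence it converges, up to sign, to the
normal field of the tangent flow at $t=-1$.

We say that a Lipschitz function $u$ on $M_{T-r^2}$, vanishing on the
boundary in case (D), \emph{separates the sheets at scale $r$} if
\[
|u|\le1,\qquad\int_{M(r)\cap B_R}(1-u\,\nu\cdot X^r)<\eps .
\]
Since $\CC_t(-u)=\CC_t(u)$, the sign of $X^r$ does not matter, and we
adjust it freely. We now define the thickness by
\[
w(r)=\sup\big\{r^2/\CC_{T-r^2}(u):\ u\text{ separates the sheets at
scale }r\big\},
\]
with $w(r)=0$ if there is no such $u$. For two parallel planes at a
small distance, $w(r)$ is comparable to that distance.

\emph{Claim 1: $w(r)>0$ for some arbitrarily small $r$.}

Along a blow-up sequence choose $t_j\in[-1,-\frac12]$ with
$\int_{B_R}(1-|a|)\to0$. Then a cut-off of $a$ separates the sheets at
scale $r_j\sqrt{-t_j}$.

\emph{Claim 2: $w(r)/r$ is bounded for small $r$.}

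Otherwise there are $u_j$, separating the sheets at scales $r_j\to0$,
with $\CC_{T-r_j^2}(u_j)/r_j\to0$. The dilated minimizers $U_j$ satisfy
$|U_j|\le1$, and their Dirichlet energy in $B_R$ tends to zero. So
$U_j-c\to0$ in $H^1$ there, for a constant $c\in[-1,1]$.

Let $\zeta\in C_c^\infty(B_R)$, $0\le\zeta\le1$, be supported near
$\hat\Sigma$ and equal to $1$ on $\Sigma\cap B_{R-1}$. We apply the
divergence theorem to $\zeta(U_j-c)X_j$ in $E^j$, and the trace
inequality on the wall. This gives
$\int_{M^j_{-1}}\zeta(u_j-c)a\to0$. By \eqref{or},
\[
\eps\ge\limsup_{j\to\infty}\int\zeta(1-u_ja)
=\limsup_{j\to\infty}\int\zeta(1-ca)\ge(m-1)\int_\Sigma\zeta>\eps,
\]
a contradiction.

\emph{Claim 3: there is $\lambda\in(0,\frac1{2R})$ such that, for all
small $r$ with $w(r)>0$, some $r'\in[\lambda r,2\lambda r]$ satisfies
$w(r')/r'\ge2w(r)/r$.}

We choose $\lambda$ below, depending only on $T$ and the constant in
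Lemma \ref{cap}. Suppose the claim fails along $r_j\to0$. Take $u_j$
separating the sheets at scale $r_j$, with capacity at most
$2r_j^2/w(r_j)$, and let it evolve by the heat equation. By the maximum
principle $|u_j|\le1$.

On the blow-up sequence put $g_j=1-u_j\sgn a$ where $|a|>a_0$, and
$g_j=0$ elsewhere. On $\{|a|>a_0\}$ this function solves the heat
equation, and $a_0g_j^2\le2(1-u_ja)$. Hence
\[
\int_{M^j_{-1}\cap B_R}g_j^2\le\frac{2\eps}{a_0}+o(1)<\frac1{32}.
\]
By Lemmas \ref{sheet}(i) and \ref{mv}, there are
$t_j\in[-4\lambda^2,-\lambda^2]$ at which both
$|\{g_j>\frac12\}\cap B_1|$ and $\int_{B_1}(1-|a|)$ tend to zero. At
time $t_j$ put
\[
u_j'=\max\{-1,\min\{1,2u_j\}\}.
\]
In $B_1$ this equals $\sgn a$ outside a set whose area tends to zero.
So for large $j$ it separates the sheets at scale
$r_j'=r_j\sqrt{-t_j}$.

Applying the same truncation to the minimizer, we see that the capacity
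of $u_j'$ is at most four times that of $u_j$ at this time. By Lemma
\ref{cap},
\[
\frac{r_j'}{w(r_j')}\le\frac{\CC_{T-r_j'^2}(u_j')}{r_j'}
\le C\Big(\frac{r_j'}{r_j}\Big)^{3/5}\frac{r_j}{w(r_j)} .
\]
If $C(2\lambda)^{3/5}\le\frac12$, this is a contradiction.

Starting from Claim 1 and iterating Claim 3, we find scales tending to
zero along which $w(r)/r\to\infty$. This contradicts Claim 2.
\end{proof}

\section{Proof of Theorems 1.1--1.3}

Theorem 1.1 is the combination of Remark 3.1(iii) and Lemma \ref{one}.

\begin{proof}[Proof of Theorem 1.2]
Suppose a tangent flow along $r_j$ has mass on $\Pi$. Then there are
$L>2$ and $\sigma_j'\to0$ such that the measure of
$M^j\cap\{d<\sigma'_j\}$ in $B_L\times[-L^2/2,-1/L]$ stays away from
zero. By Lemma \ref{w2} there are
$\tilde r_j\in[Lr_j,Lr_j/\lambda]$ with
$w(\tilde r_j)\ge c_0\tilde r_j$. Apply Lemma \ref{w1} to the scales
$\tilde r_j$, with $\sigma_j=4\sigma_j'$ and $\delta=\lambda^2/L^3$. It
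shows that this measure tends to zero, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem 1.3]
If $0\in\Om$, we apply Lemma \ref{one} in case (D). If $\theta=\pi/2$,
we apply Theorems 1.1 and 1.2. So let $0\in S$ and $b>0$. By Theorem
1.2, Remark 3.1(ii) and (I), the tangent flow is given by a smooth
shrinker, properly embedded in $\{x_3>0\}$, with locally constant
multiplicity. Suppose a component $\Sigma$ has multiplicity $m\ge2$.

Let $\zeta\in C_c^\infty(B_L)$, $\zeta\ge0$. The vector field
$\zeta\,(1-d/\eps)_+(\nu\cdot N-b)^2\nabla d$ vanishes on $\p M^j_t$.
Integrating its divergence over $t\in[-2,-1]$ and using \eqref{bd}, we
get
\begin{equation}\label{fl}
\frac1\eps\iint_{\{d<\eps\}}\zeta(\nu\cdot N-b)^2|\nabla d|^2
\le C\iint_{\{d<\eps\}\cap B_L}(1+|A|)
\le C\Big(\iint_{\{d<\eps\}\cap B_L}1\Big)^{1/2}.
\end{equation}
Let $j\to\infty$ and then $\eps\to0$. The right side tends to zero by
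Theorem 1.2.

At a good time, the two orientations of $\Sigma_t=\sqrt{-t}\,\Sigma$
appear in the limit with densities $m_\pm$, where $m_++m_-=m$. By
\eqref{or}, $|m_+-m_-|\le1$, so $m_\pm\ge\frac12$. Since
$\frac12(s-b)^2+\frac12(-s-b)^2\ge b^2$, \eqref{fl} and Fatou's lemma
give
\[
\frac{b^2}\eps\int_{-2}^{-1}\!\int_{\Sigma_t\cap\{x_3<\eps\}}
\zeta|\nabla x_3|^2\to0\qquad\text{as }\eps\to0 .
\]
By scaling, $\eps^{-1}\int_{\Sigma\cap B_L\cap\{x_3<\eps\}}
|\nabla x_3|^2\to0$ for every $L$.

On a shrinker, $\dv^\top(\gamma\nabla x_3)=-\frac12x_3\gamma$. Multiply
by $\zeta\min\{1,x_3/\eps\}$, integrate by parts and let $\eps\to0$. We
obtain
\[
\frac12\int_\Sigma\zeta x_3\gamma
=\int_\Sigma\gamma\,\nabla\zeta\cdot\nabla x_3 .
\]
Letting $\zeta$ increase to $1$ gives $\int_\Sigma x_3\gamma=0$. This
is impossible, since $x_3>0$ on $\Sigma$.
\end{proof}

\begin{proof}[Proof of Corollaries 1.1 and 1.2]
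By Theorems 1.1 and 1.2 and by (III), the convergence to a nonzero
tangent flow is locally smooth, with multiplicity one.

If $M_0$ is a disc, every compact part of $\hat\Sigma$ embeds in the
double of a disc, which is a sphere. So any two loops in $\hat\Sigma$
have even intersection number. By Brendle's theorem \cite{Br}, a
properly embedded shrinker with this property is a plane, a round
sphere or a round cylinder.

If $H$ is bounded, then $\vec H=0$ and $x^\perp=0$ on $\hat\Sigma$. So
$\hat\Sigma$ is a smooth cone, that is, a plane. By (III), $|A|$ is
bounded near $(x_0,T)$ for every $x_0\in\overline\Om$. By compactness
it is bounded on the whole flow.
\end{proof}

\end{document}
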